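\documentclass[10pt,oneside,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\fA}{\mathfrak{A}}
\DeclareMathOperator*{\Res}{Res}

\begin{document}

\title{On the Irrationality of Heine's Series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $q$ be the reciprocal of an integer of modulus at least $2$. We prove that Heine's series ${}_2\phi_1(a,b;c;q,z)$ is irrational at all rational values of $a,b,c,z$, unless it terminates or its normalized tails are given by a rational function. This settles, for Heine's series, the irrationality problem for basic hypergeometric series with numerator parameters. The proof represents one moment functional first in base $q$ and then in base $1/q$, and estimates its Gram determinants. We give applications to Fine's function, to balanced quotients of infinite products, and to the $q$-beta function.
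\end{abstract}

\subjclass[2020]{Primary 11J72, 33D15, Secondary 33D45, 41A21.}

\keywords{Heine's series, irrationality, moment functionals, inversion of the base, Hankel determinants, cyclotomic polynomials, multipoint Pad\'e approximation, $q$-Gauss sum, $q$-beta function.}

\maketitle

\tableofcontents

\section{Introduction}

Heine's series
\begin{equation}\label{eqHeine}
{}_2\phi_1(a,b;c;q,z)=\sum_{k=0}^\infty\frac{(a,b;q)_k}{(q,c;q)_k}\,z^k
\end{equation}
is the basic analogue of the Gauss hypergeometric function \cite{GR}. The arithmetic of $q$-series at $q=1/p$, with $p$ an integer, goes back to Tschakaloff \cite{Tsc} and Lototsky \cite{Lot}, who treated the partial theta function and the $q$-exponential function. Wider classes of series were covered in \cite{Sti}, \cite{Bez1}, \cite{AKV} and \cite{Roc}. For \eqref{eqHeine} itself the known results concern special parameters. When $b=c$ the series is a quotient of two $q$-exponentials, which falls under \cite{Bez1}. When $a=q$ and $c=bq$ it is a generalized $q$-logarithm, whose irrationality was proved by Zudilin \cite{Zud} after the work of Borwein \cite{Bor}. Certain modular values are transcendental by Nesterenko's theorem \cite{Nes}, and recent irrationality measures for particular $q$-series are in \cite{KY}. Zudilin \cite[\S\S 2, 6]{Zud} pointed out that no method was available for series with $q$-shifted factorials in the numerator and generic parameters. To our knowledge the irrationality of \eqref{eqHeine} for general rational parameters has remained open.

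We solve this problem for every integer $p$ with $|p|\ge2$. Theorem \ref{thmMain} says that a nonterminating series \eqref{eqHeine} with rational parameters has a rational sum only if the quotient of its $k$th tail by its $k$th term is a rational function of $q^k$, regular at the origin. In particular, for nonzero rational $a,b,c,z$ the sum is irrational whenever it is defined, none of $a,b,c/a,c/b$ is an integral power of $q$, and $abz/c$ is not a negative integral power of $q$. The theorem includes the analytic continuation in $z$ and confluent cases such as ${}_1\phi_1$.

Our use of two bases has a parallel in the construction of $2D$ orthogonal $q$-polynomials by Ismail and Zhang \cite{IZ}, where a general ${}_2\phi_1$ occurs in the generating function of the $q$-disk polynomials. In that work one explicit formula, read in base $q$ and in base $1/q$, produces two families of polynomials. Each family has its own orthogonality measure on circles whose radii form a geometric progression. We work with a single moment functional attached to \eqref{eqHeine}. In base $q$ it is governed by two geometric progressions, and this makes its Gram determinant small. In base $1/q$ it is carried by three other progressions, and this bounds the power of $p$ and the cyclotomic factors in the denominator of the determinant.

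Several ingredients have a history. Hankel determinants were brought into the arithmetic of $q$-series by B\'ezivin \cite{Bez2}. Cyclotomic factors of such determinants were exploited by Krattenthaler, Rochev, V\"a\"an\"anen and Zudilin \cite{KRVZ}, and Lemma \ref{lemL0} is a result of the same kind. The use of a rational weight with a growing number of poles, together with an estimate for the denominator of the whole determinant as a polynomial in the unknown number, comes from Fauzan's work on $\zeta(5)$ \cite{Fau}; see also \cite{FLSZ}. Our nonvanishing argument is a multipoint version of Kronecker's rationality criterion.

Section 2 contains the notation and a few standard facts. In Section 3 we introduce the tail function and state the main theorem. Section 4 defines the moment functional and estimates its Gram determinant, while Section 5 treats the same functional in base $1/q$. Section 6 is devoted to the cyclotomic factors. In Section 7 we show that infinitely many of the determinants are nonzero, and Section 8 completes the proof. Section 9 has the applications.

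\section{Preliminaries}

The notation for $q$-shifted factorials is that of \cite{GR}. We write $x_+=\max\{x,0\}$ and $q^{\Z}=\{q^m:m\in\Z\}$. The $q$-Gauss sum is \cite[(II.8)]{GR}
\begin{equation}\label{eqGauss}
{}_2\phi_1(a,b;c;q,c/ab)=\frac{(c/a,c/b;q)_\infty}{(c,c/ab;q)_\infty},\qquad |c/ab|<1.
\end{equation}

Let $\Phi_d$ be the $d$th cyclotomic polynomial and $\varphi(d)$ its degree. M\"obius inversion gives
\begin{equation}\label{eqPhi}
|\Phi_d(q)|\le 1/(|q|;|q|)_\infty,\qquad |q|<1.
\end{equation}
The classical relation $\sum_{d\le y}\varphi(d)/d\sim 6y/\pi^2$ implies
\begin{equation}\label{eqMertens}
\sum_{d\ge1}\varphi(d)\,e(d/n)=\frac{6n^2}{\pi^2}\int_0^\infty x\,e(x)\,dx+o(n^2),\qquad n\to\infty,
\end{equation}
whenever $xe(x)$ is bounded, piecewise continuous and of bounded support.

For $m\in\Z$ we set $T(m)=\sum_{l\ge0}(m-1-3l)_+$. Then $T(m)=0$ for $m\le1$, and $T(m+3)=T(m)+m+2$ for $m\ge-1$. By induction,
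\begin{equation}\label{eqT}
T(m)\le m(m+1)/6,\qquad m\in\Z.
\end{equation}

Two expansions of determinants will be used. If $M$ and $M'$ are $h\times h$ matrices, then
\begin{equation}\label{eqLaplace}
\det(M+M')=\sum_{r=0}^h\ \sum_{|I|=|I'|=r}\pm\det M_{I^c,I'^c}\,\det M'_{I,I'}.
\end{equation}
If $M=\big(\sum_y w(y)y^{i+k}\big)_{0\le i,k<h}$, then by the Cauchy--Binet formula each minor of order $r$ of $M$ has the form
\begin{equation}\label{eqCB}
\sum_{y_1,\dots,y_r} s(y_1,\dots,y_r)\prod_{i<k}(y_i-y_k)^2\prod_{i=1}^r w(y_i).
\end{equation}
The sum is over $r$-element sets of nodes, and $s$ is a polynomial with integer coefficients, namely a product of two Schur polynomials. When $r=h$ we have $s=1$.

For a rational function $f$ of $q$ and other indeterminates, $\deg_qf$ is the degree in $q$ of the numerator minus that of the denominator, and $v_d(f)$ is the exponent of $\Phi_d(q)$ in $f$. Both $-\deg_q$ and $v_d$ are valuations.

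\begin{lem}\label{lemVal}
Let $v$ be $-\deg_q$ or $v_d$, and let $z$ be one of the other indeterminates. If every coefficient in the expansion of $f$ at $z=\infty$ has valuation at least $\mu$, then $v(f)\ge\mu$.
\end{lem}

\begin{proof}
The valuation of a polynomial in $z$ is the least valuation of its coefficients. Write $f=g/g'$ with $g,g'$ polynomials in $z$. Comparing coefficients in $g=fg'$ gives $v(g)\ge\mu+v(g')$.
\end{proof}

\section{The Tail Function}

Let $p$ be an integer with $|p|\ge2$, let $q=1/p$, and put
\[
A(u)=A_0+A_1u+A_2u^2,\qquad B(u)=(1-qu)(1-cu)=B_0+B_1u+B_2u^2,
\]
where $A_0,A_1,A_2,c\in\Q$. We assume that
\begin{equation}\label{eqHyp}
A_0q^m\ne1,\qquad cq^m\ne1,\qquad A(q^m)\ne0,\qquad m=0,1,2,\dots.
\end{equation}
The \emph{tail function} $F(u)=\sum_{m\ge0}F_mu^m$ is the power series solution of
\begin{equation}\label{eqFE}
B(u)\big(F(u)-1\big)=A(u)F(qu).
\end{equation}
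Equivalently, with $F_{-1}=F_{-2}=0$ and $B_m=0$ for $m>2$,
\begin{equation}\label{eqRec}
(1-A_0q^m)F_m+(B_1-A_1q^{m-1})F_{m-1}+(B_2-A_2q^{m-2})F_{m-2}=B_m.
\end{equation}

\begin{thm}\label{thmF}
The series $F$ converges near the origin. The function $G(u)=(qu,cu;q)_\infty F(u)$ is entire, and there is a constant $C$ such that
\begin{equation}\label{eqG}
|G(u)|\le C^{\tau+1}|p|^{\tau^2},\qquad |u|\le|p|^\tau,\quad \tau=0,1,2,\dots.
\end{equation}
Moreover, if $|A_0|<1$ then
\begin{equation}\label{eqSeries}
F(u)=\sum_{k=0}^\infty\frac{A(u)A(qu)\cdots A(q^{k-1}u)}{(qu,cu;q)_k}.
\end{equation}
\end{thm}

\begin{proof}
The coefficients in \eqref{eqRec} are bounded and $1-A_0q^m$ is bounded away from zero, so $F_m$ grows at most geometrically. Equation \eqref{eqFE} becomes
\[
G(u)=(qu,cu;q)_\infty+A(u)G(qu),
\]
which continues $G$ to the whole plane. If $M_\tau$ is the maximum of $|G|$ on $|u|\le|p|^\tau$, it also gives $M_\tau\le C_1^{\tau+1}|p|^{\tau^2}+C_1|p|^{2\tau}M_{\tau-1}$ for a constant $C_1$. Now \eqref{eqG} follows by induction. Iterating \eqref{eqFE} gives \eqref{eqSeries}.
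\end{proof}

Thus $F$ is meromorphic, and by \eqref{eqHyp} it is holomorphic at $0$ and at $1,q,q^2,\dots$. Put
\[
\xi=F(1).
\]
When $A(u)=z(1-au)(1-bu)$ and $|z|<1$, the number $\xi$ is the sum \eqref{eqHeine}. The construction is holomorphic in $z\notin\{1,q^{-1},q^{-2},\dots\}$, so for $|z|\ge1$ it gives the analytic continuation of \eqref{eqHeine}. The choice $A(u)=-zu(1-au)$ gives ${}_1\phi_1(a;c;q,z)$. The last condition in \eqref{eqHyp} says that the series does not terminate.

Our main result is the following.

\begin{thm}\label{thmMain}
Assume \eqref{eqHyp}. Then $\xi$ is a rational number if and only if $F$ is a rational function.
\end{thm}

The proof occupies Sections 4--8. We first draw an explicit consequence.

\begin{cor}\label{corMain}
Let $a,b,c,z$ be nonzero rational numbers with $c,z\notin\{1,q^{-1},q^{-2},\dots\}$. Assume that
\[
a,\ b,\ c/a,\ c/b\notin q^{\Z},\qquad abz/c\notin\{q^{-1},q^{-2},\dots\}.
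\]
Then ${}_2\phi_1(a,b;c;q,z)$ is irrational.
\end{cor}

\begin{proof}
Take $A(u)=z(1-au)(1-bu)$, and suppose that $F$ is rational. If $F$ has poles, let $u_1$ be one of largest modulus. The left-hand side of \eqref{eqFE} is regular at $u_1/q$, so $A(u_1/q)=0$. Hence $u_1$ is $q/a$ or $q/b$. But by Theorem \ref{thmF} all poles lie in $q^{\Z}\cup c^{-1}q^{\Z}$, contrary to the assumptions. So $F$ is a nonzero polynomial, of degree $m$ say. Since $A$ and $B$ are coprime, $B(u)$ divides $F(qu)$, and $m\ge2$. The leading coefficients in \eqref{eqFE} now give $abz/c=q^{1-m}$, which is excluded.
\end{proof}

We shall need the values of $F$ on the lattice $\{q^j\}$. Define linear polynomials $f_j(X)$ by
\begin{equation}\label{eqfj}
f_0(X)=X,\qquad f_{j+1}(X)=\frac{B(q^j)}{A(q^j)}\big(f_j(X)-1\big).
\end{equation}
Then $F(q^j)=f_j(\xi)$, and
\begin{equation}\label{eqalpha}
f_j(X)=f_j(0)+\frac{X}{\alpha_j},\qquad \alpha_j=\frac{A(1)A(q)\cdots A(q^{j-1})}{(q,c;q)_j}.
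\end{equation}

\section{A Moment Functional}

A triple of integers $(h,K,N)$ is called \emph{admissible of level} $n\ge1$ if
\[
26n\le h\le26(n+1),\qquad 25n\le K\le25(n+1),\qquad n\le N\le n+1.
\]
All asymptotic estimates refer to $n\to\infty$ and are uniform over such triples. Put $D=2h-K+N=28n+O(1)$ and
\[
W(u)=(qu;q)_N,\qquad \omega(u)=u^D\prod_{j=0}^{K-1}(u-q^j).
\]
Note that $\deg\omega=2h+N$. For a polynomial $P$ we define
\begin{equation}\label{eqLambda}
\Lambda(P)=\Res_{u=0}\frac{P(u)W(u)F(u)}{\omega(u)}+\sum_{j=0}^{K-1}\frac{P(q^j)W(q^j)}{\omega'(q^j)}\,f_j(X).
\end{equation}
The Gram determinant of $\Lambda$ is
\begin{equation}\label{eqDelta}
\Delta(X)=\det\big(\Lambda(u^{i+k})\big)_{0\le i,k<h}.
\end{equation}
These definitions involve only \eqref{eqRec} and \eqref{eqfj}, so they also make sense when $q,A_0,A_1,A_2,c$ are indeterminates. For the numerical values of Section 3 and $X=\xi$ we have
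\begin{equation}\label{eqContour}
\Lambda(P)=\frac1{2\pi i}\oint\frac{P(u)W(u)F(u)}{\omega(u)}\,du,
\end{equation}
where the contour encloses the zeros of $\omega$ and no pole of $PWF$.

\begin{thm}\label{thmSize}
For the numerical values of Section 3,
\[
|\Delta(\xi)|\le|p|^{-h^3/6-h^2N/2+O(n^2)}=|p|^{-9802n^3/3+O(n^2)}.
\]
\end{thm}

\begin{proof}
For $0\le i<h$ put $\tau_i=\min\{i,\lfloor(i+N)/2\rfloor\}$ and
\[
P_i(u)=u^{h-1-i}\,(cu;q)_{\tau_i}\,(q^{N+1}u;q)_{(\tau_i-N)_+}.
\]
This polynomial has degree less than $h$, and its lowest term is $u^{h-1-i}$. Hence $\Delta=\pm\det(\Lambda(P_iu^k))$. We claim that
\begin{equation}\label{eqEntry}
|\Lambda(P_iu^k)|\le|p|^{\tau_i^2-(h+N+i-k)\tau_i+O(n)},\qquad 0\le i,k<h.
\end{equation}
Fix a positive integer $s$ with $|q^s|\le1/2$ and $|cq^s|\le1/2$. If $\tau_i\le s$, take in \eqref{eqContour} a fixed contour that separates $\{0,1,q,q^2,\dots\}$ from the poles of $F$. The integrand on it is at most $e^{O(n)}$, which proves \eqref{eqEntry} in this case. If $\tau=\tau_i>s$, write
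\[
P_i(u)W(u)F(u)=\frac{u^{h-1-i}\,G(u)}{(q^{1+\max\{N,\tau\}}u,\;cq^\tau u;q)_\infty}.
\]
On the disk $|u|\le|p|^{\tau-s}$ the denominator is bounded away from zero. On the boundary circle $|\omega(u)|\ge(|q|;|q|)_\infty|u|^{2h+N}$. We integrate over this circle and use \eqref{eqG}, and \eqref{eqEntry} follows.

Since $\tau_i$ is nondecreasing, $\sum_i\sigma(i)\tau_i\le\sum_ii\tau_i$ for every permutation $\sigma$ of $\{0,\dots,h-1\}$. Therefore
\[
\log_{|p|}|\Delta(\xi)|\le-\sum_{i=0}^{h-1}\tau_i(h+N-\tau_i)+O(n^2).
\]
Up to $O(n^2)$ the sum is
\[
\int_0^N\tau(h+N-\tau)\,d\tau+2\int_N^{(h+N)/2}\tau(h+N-\tau)\,d\tau=\frac{h^3}6+\frac{h^2N}2 .\qedhere
\]
\end{proof}

From here to the end of Section 6 we regard $q,A_0,A_1,A_2,c,X$ as indeterminates. Put
\begin{equation}\label{eqOmega}
\Omega=\prod_{m=0}^{D-1}(1-A_0q^m)^{\min\{h,D-m\}}\prod_{j=0}^{K-1}A(q^j)^{K-1-j}.
\end{equation}

\begin{thm}\label{thmDen}
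If $e_1,\dots,e_{K-1}$ are integers with $v_d(\Delta)\ge-e_d$, then
\begin{equation}\label{eqTilde}
\widetilde\Delta:=\Delta\,\Omega\prod_{d=1}^{K-1}\Phi_d(q)^{e_d}\ \in\ \Z[q,q^{-1},A_0,A_1,A_2,c,X].
\end{equation}
The total degree of $\widetilde\Delta$ in $A_0,A_1,A_2,c,X$ is $O(n^2)$.
\end{thm}

\begin{proof}
The ring in \eqref{eqTilde} is factorial. By \eqref{eqRec} and \eqref{eqfj}, the products $(A_0;q)_{m+1}F_m$ and $A(1)\cdots A(q^{j-1})f_j$ belong to it and have total degrees $O(m+1)$ and $O(j+1)$ in $A_0,A_1,A_2,c,X$. This gives the assertion on the degree. It also shows that the only primes in the denominators of the entries are $1-A_0q^m$, $A(q^j)$ and the $\Phi_d(q)$ with $d<K$. The last of these come from the $\omega'(q^j)$. Those of the first two kinds occur at most to the first power.

The entry $\Lambda(u^{i+k})$ involves only $F_0,\dots,F_{D-1-i-k}$. So $1-A_0q^m$ occurs only in the rows with $i<D-m$, and there are $\min\{h,D-m\}$ of them. The prime $A(q^j)$ occurs only in $f_{j+1},\dots,f_{K-1}$, and each of these contributes a matrix of rank one to \eqref{eqDelta}. By \eqref{eqLaplace} its exponent in the denominator of $\Delta$ is at most $K-1-j$.
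\end{proof}

Since $\deg_qA(q^j)=2j$, we have
\begin{equation}\label{eqDegOmega}
\deg_q\Omega=\frac{D^3-(D-h)^3}6+\frac{K^3}3+O(n^2)=\frac{26597}3\,n^3+O(n^2).
\end{equation}

\section{A Second Representation}

We now write $A(u)=z(1-au)(1-bu)$ with new indeterminates $z,a,b$. This changes neither $\deg_q\Delta$ nor $v_d(\Delta)$. Let $\LL=\Q(a,b,c,q)$. The counterpart of \eqref{eqSeries} in base $1/q$ is the formal series in $1/z$
\begin{equation}\label{eqFstar}
F^*(u)=-\sum_{k=1}^\infty z^{-k}\rho_k(u),\qquad \rho_k(u)=\frac{(u,cu/q;q^{-1})_k}{(au/q,bu/q;q^{-1})_k}\in\LL(u).
\end{equation}
Values and residues of $F^*$ are taken term by term and lie in $\LL((1/z))$. Each $\rho_k$ is bounded at infinity. Its poles are simple and belong to
\[
Y=\{q^t/a,\ q^t/b:\ t\in\Z\},
\]
with $1\le t\le k$.

\begin{thm}\label{thmSecond}
We have $\Lambda=\Lambda_0+X\Lambda_1$, where for $\deg P\le2h-2$
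\begin{align}
\Lambda_0(P)&=-\sum_{y\in Y}\Res_{u=y}\frac{P(u)W(u)F^*(u)}{\omega(u)},\label{eqL0}\\
\Lambda_1(P)&=\sum_{j=0}^{K-1}\frac{W(q^j)}{\alpha_j\,\omega'(q^j)}\,P(q^j).\label{eqL1}
\end{align}
Moreover
\begin{equation}\label{eqDegDelta}
\deg_q\Delta\le\frac{h(N^2-K^2)}2+\frac{K^3}{12}-\frac{(2h-K)^3}{60}+O(n^2)=-\frac{214139}{30}\,n^3+O(n^2).
\end{equation}
\end{thm}

\begin{proof}
Formula \eqref{eqL1} comes from \eqref{eqalpha}. Since $z^{-k}\rho_k(u)=\prod_{i=1}^kB(q^{-i}u)/A(q^{-i}u)$, the series $F^*$ satisfies \eqref{eqFE}. Its Taylor coefficients at $u=0$ therefore satisfy \eqref{eqRec}, and they equal the $F_m$. We have $F^*(1)=0$, because each $\rho_k$ contains the factor $1-u$. Hence $F^*(q^j)=f_j(0)$. So $\Lambda_0(P)$ is the sum of the residues of $PWF^*/\omega$ at the zeros of $\omega$. As $PW\rho_k/\omega=O(u^{-2})$ at infinity, \eqref{eqL0} follows.

Thus $\Lambda(P)=\sum_yw(y)P(y)$, where $y$ runs through the nodes $q^t$ with $0\le t<K$ and the nodes $q^t/a$, $q^t/b$ with $t\ge1$. The sum converges $1/z$-adically. Each of these nodes has $\deg_qy=t$, and there are at most three for each $t$. We claim that every coefficient of $w(y)$, as a series in $1/z$, has degree in $q$ at most
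\begin{equation}\label{eqWeight}
\binom{N+1}2-(2h-2)t-\sum_{j=0}^{K-1}(j-t)_+.
\end{equation}
Indeed $\deg_qW(y)=Nt+\binom{N+1}2$. For $y=q^t/a$ or $q^t/b$ we have $\deg_q\omega(y)=(D+K)t+\sum_j(j-t)_+$. Also $\deg_q\Res_y\rho_k\le2t$, since the $i$th factor of $\rho_k$ contributes at most $1$ for $i\le t$ and $0$ for $i>t$, while taking the residue contributes a further $t$. For $y=q^t$ the degree of $\omega'(y)$ is smaller by $t$ than the degree just given for $\omega(y)$, and $\deg_q(1/\alpha_t)=t$. In both cases \eqref{eqWeight} follows from $D+K-N=2h$.

Now apply \eqref{eqCB} with $r=h$. Order a set of $h$ nodes by their degrees $t_0\le t_1\le\dots\le t_{h-1}$, so that $t_i\ge\lfloor i/3\rfloor$. The squared Vandermonde determinant has degree $2\sum_iit_i$. By Lemma \ref{lemVal},
\[
\deg_q\Delta\le\max_{t_i\ge\lfloor i/3\rfloor}\ \sum_{i=0}^{h-1}\Big\{\binom{N+1}2-2(h-1-i)t_i-\sum_{j=0}^{K-1}(j-t_i)_+\Big\}.
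\]
The $i$th summand does not increase for $t_i\ge K$, so we may assume $t_i\le K$. With $s_i=K-2h+2i$, it then equals
\[
\tfrac12\big(N^2-K^2+s_i^2-(t_i-s_i)^2\big)+O(n).
\]
Furthermore $(t_i-s_i)^2\ge(2h-K-5i/3)_+^2-O(n)$. Up to $O(n^2)$ we have
\[
\sum_{i=0}^{h-1}\frac{s_i^2}2=\frac{K^3+(2h-K)^3}{12},\qquad
\sum_{i=0}^{h-1}\frac{(2h-K-5i/3)_+^2}2=\frac{(2h-K)^3}{10},
\]
and \eqref{eqDegDelta} follows.
\end{proof}

\section{Cyclotomic Factors}

Fix $d$ with $1\le d<K$ and write $v=v_d$. For $0\le\kappa<d$ let $n_\kappa$ be the number of $j\in\{0,\dots,K-1\}$ with $j\equiv\kappa\pmod d$, and put
\[
m_\kappa=n_\kappa-\lfloor(\kappa+N)/d\rfloor.
\]

\begin{thm}\label{thmCyc}
For every integer $\lambda\ge0$ we have $v_d(\Delta)\ge-E_d(\lambda)$, where
\begin{equation}\label{eqE}
E_d(\lambda)=\sum_{\kappa=0}^{d-1}T(m_\kappa+\lambda)+\lambda(\lambda+1)d-\lambda h.
\end{equation}
\end{thm}

The proof rests on two lemmas about the $h\times h$ matrices $M_0=(\Lambda_0(u^{i+k}))$ and $M_1=(\Lambda_1(u^{i+k}))$.

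\begin{lem}\label{lemL0}
Every minor of order $r$ of $M_0$ has valuation at least $\sum_{i=0}^{r-1}\lfloor i/(2d)\rfloor$.
\end{lem}

\begin{proof}
Let $O$ be the valuation ring of $v$ in $\LL$, and let $\epsilon=q^d-1$, so that $v(\epsilon)=1$. Let $\fA$ be the ring generated over $O$ by $z$, $u$, $1/u$ and all $1/(u-q^j)$ with $j\in\Z$. It is stable under $u\mapsto q^{\pm1}u$. Checking on generators shows that $g(q^du)-g(u)\in\epsilon\fA$ for all $g\in\fA$. For $g\in\fA$ define
\[
\langle g\rangle=\sum_{y\in Y}\Res_{u=y}\frac{g(u)F^*(u)}u .
\]
By \eqref{eqL0}, $\Lambda_0(P)=-\langle uPW/\omega\rangle$ when $\deg P\le2h-2$, and $uW/\omega\in\fA$.

We first show that $\langle g\rangle\in O((1/z))$. Each coefficient of $\langle g\rangle$ is a finite sum of expressions $\sum_y\Res_y g_1/(g_2g_3)$. Here $g_1\in O[u]$, $g_2$ is a product of factors $u$ and $u-q^j$, $g_3$ is a product of factors $u-y$ with $y\in Y$, and the sum is over the zeros of $g_3$. The resultant of $g_2$ and $g_3$ is a unit of $O$, because $a$ and $b$ are indeterminates. So $g_2$ is invertible modulo $g_3$ in $O[u]$. The sum of residues is the coefficient of $u^{\deg g_3-1}$ in the remainder of $g_1g_2^{-1}$ modulo $g_3$, and it lies in $O$.

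Next, $Y$ is invariant under multiplication by $q$, and elements of $\fA$ have no poles in $Y$. Substituting $qu$ for $u$ and using \eqref{eqFE} for $F^*$, we get
\[
\langle g(u)A(u/q)\rangle=\langle g(qu)B(u)\rangle.
\]
Put $B^{[d]}(u)=\prod_{i=0}^{d-1}B(q^iu)$ and $\Pi(u)=\prod_{i=1}^dA(q^{-i}u)-B^{[d]}(u)$. Applying the last identity $d$ times gives
\begin{equation}\label{eqParts}
\langle g\,\Pi\rangle=\big\langle\big(g(q^du)-g(u)\big)B^{[d]}(u)\big\rangle,\qquad g\in\fA.
\end{equation}

We claim that for $f\in\fA$ and $m\ge0$ all coefficients of $\langle\Pi^mf\rangle$ have valuation at least $m/2$. The case $m=0$ has been proved. For $m\ge1$ take $g=\Pi^{m-1}f$ in \eqref{eqParts}. The binomial theorem shows that
\[
g(q^du)-g(u)\in\epsilon\,\Pi^{m-1}\fA+\sum_{l=1}^{m-1}\epsilon^l\,\Pi^{m-1-l}\fA .
\]
Since $1+(m-1)/2\ge m/2$ and $l+(m-1-l)/2\ge m/2$, the claim follows by induction.

Finally, $\Pi$ has degree $2d$ in $u$ and coefficients in $O[z]$, and its leading coefficient has valuation $0$. Write $i=2d\mu_i+\nu_i$ with $0\le\nu_i<2d$. The polynomials $u^{\nu_i}\Pi^{\mu_i}$, $0\le i<h$, are obtained from the $u^i$ by a triangular matrix that is invertible over the valuation ring of $v$ in $\LL(z)$. By the claim and Lemma \ref{lemVal}, the $(i,k)$ entry of the Gram matrix of $\Lambda_0$ in the new basis has valuation at least $(\mu_i+\mu_k)/2$. Its minors of order $r$ thus have valuation at least $\mu_0+\dots+\mu_{r-1}$. The minors of $M_0$ are integral combinations of these.
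\end{proof}

\begin{lem}\label{lemL1}
Every minor of order $r$ of $M_1$ has valuation at least
\[
-\max_{r_0+\dots+r_{d-1}=r}\ \sum_{\kappa=0}^{d-1}\ \sum_{l=0}^{r_\kappa-1}(m_\kappa-1-3l).
\]
\end{lem}

\begin{proof}
Let $j=\kappa+ld$ with $0\le\kappa<d$. Up to a factor of valuation $0$, the quotient $W(q^j)/\alpha_j$ equals $(q;q)_{j+N}$, whose valuation is $l+\lfloor(\kappa+N)/d\rfloor$. Also $v(\omega'(q^j))=n_\kappa-1$. So the mass at $q^j$ in \eqref{eqL1} has valuation $l+1-m_\kappa$.

Consider a term of \eqref{eqCB} that has $r_\kappa$ nodes $q^j$ with $j\equiv\kappa\pmod d$. The squared Vandermonde determinant has valuation $2\sum_\kappa\binom{r_\kappa}2$. The values of $l$ in one class are distinct, so their sum is at least $\binom{r_\kappa}2$. The term therefore has valuation at least $\sum_\kappa\{3\binom{r_\kappa}2-r_\kappa(m_\kappa-1)\}$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmCyc}]
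Apply \eqref{eqLaplace} to $M_0+XM_1$. By the two lemmas, $-v(\Delta)$ is at most a sum of $h$ numbers. Of these, $r$ have the form $m_\kappa-1-3l$ with distinct pairs $(\kappa,l)$, and $h-r$ have the form $-\lfloor i/(2d)\rfloor$ with distinct $i$. Add $\lambda$ to each of the $h$ numbers and pass to positive parts. This gives
\[
-v(\Delta)+\lambda h\le\sum_{\kappa=0}^{d-1}\sum_{l\ge0}(m_\kappa+\lambda-1-3l)_++\sum_{i\ge0}\big(\lambda-\lfloor i/(2d)\rfloor\big)_+ .
\]
The last sum is $\lambda(\lambda+1)d$.
\end{proof}

From now on $e_d=\big(\min_{\lambda\ge0}E_d(\lambda)\big)_+$.

\begin{thm}\label{thmSum}
For all large $n$,
\[
\sum_{d=1}^{K-1}\varphi(d)\,e_d\le1537\,n^3,\qquad \sum_{d=1}^{K-1}e_d=O(n^2\log n).
\]
\end{thm}

\begin{proof}
Let $x=d/n$. We show that
\begin{equation}\label{eqed}
e_d\le n\,e(x)+O(n/d),
\end{equation}
where $e(x)=0$ for $x>25$ and otherwise $e(x)$ is given by the following table. The second column is the value of $\lambda$ used, and the last is an upper bound for $\int xe(x)\,dx$ over the range in the first.
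\[
\renewcommand{\arraystretch}{1.25}
\begin{array}{c|c|c|r}
\text{range of }x&\lambda&e(x)&\text{integral}\\ \hline
{[13,\,25]}&0&25-x&1224.00\\
{[25/2,\,13]}&0&x-1&74.92\\
{[26/3,\,25/2)}&0&24-x&539.62\\
{[25/3,\,26/3)}&1&2x-2&42.51\\
{[13/2,\,25/3)}&1&23-x&211.38\\
{[25/4,\,13/2)}&1&3x-3&25.71\\
{[25/6,\,25/4)}&1&22-x&181.45\\
(0,\,25/6)&\lfloor54/(7x)\rfloor&\dfrac{186}{7x}+13+\dfrac x6&227.59
\end{array}
\]

Assume first that $x\ge25/6$, so that $d>N$. Then $m_\kappa=n_\kappa-1$ for $\kappa\ge d-N$, and $m_\kappa=n_\kappa$ otherwise. Since $n_\kappa>k$ exactly when $\kappa+kd<K$, we find for $k\ge0$
\[
S_k:=\sum_{\kappa=0}^{d-1}(m_\kappa-k)_+=(K-kd)_+-\min\big\{N,\,(K+N-(k+1)d)_+\big\}.
\]
Hence $S_k=n\big[(25-kx)_+-\min\{1,(26-(k+1)x)_+\}\big]+O(1)$. By \eqref{eqE} and the definition of $T$,
\begin{align*}
E_d(0)&=S_1&&\text{if }x\ge26/3,\\
E_d(1)&=S_0+S_3+2d-h+O(1)&&\text{if }x\ge25/6.
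\end{align*}
These two formulas give the first seven rows, and also \eqref{eqed} for $x>25$.

Now assume that $x<25/6$. The numbers $m_\kappa$ have mean $(K-N)/d=24/x+O(1/d)$. They lie in an interval of length $2$, so their variance is at most $1$. Put $\theta=54/(7x)$ and $\lambda=\lfloor\theta\rfloor$. Then \eqref{eqT} gives, up to an error $O(n/d^2)$,
\begin{align*}
\frac{E_d(\lambda)}d&\le\frac16\Big[\Big(\frac{24}x+\lambda\Big)\Big(\frac{24}x+\lambda+1\Big)+1\Big]+\lambda(\lambda+1)-\frac{26\lambda}x\\
&=\frac76(\lambda-\theta)(\lambda+1-\theta)+\frac{186}{7x^2}+\frac{13}x+\frac16 .
\end{align*}
The first term in the second line is not positive. This gives the last row and proves \eqref{eqed}.

The second assertion of the theorem follows at once from \eqref{eqed}. The entries in the last column add up to $2527.18$, and $6/\pi^2<0.608$. Since $0.608\times2527.18<1536.6$, the first assertion follows from \eqref{eqMertens}.
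\end{proof}

\section{Nonvanishing}

We return to the numerical values of Section 3.

\begin{thm}\label{thmNonzero}
If $F$ is not a rational function, then $\Delta(\xi)\ne0$ for admissible triples of arbitrarily high level.
\end{thm}

\begin{proof}
Suppose that $\Delta(\xi)=0$ for all admissible triples of level at least $n_0$. For each of them there is a polynomial $P\ne0$ of degree less than $h$ with $\Lambda(Pu^k)=0$ for $0\le k<h$. Let $Q$ be the polynomial of degree less than $2h+N$ that interpolates $PWF$ at the zeros of $\omega$, with multiplicities. By \eqref{eqContour}, $\Lambda(Pu^k)$ is the coefficient of $u^{-k-1}$ in the expansion of $Q/\omega$ at infinity. Hence $\deg Q\le h+N-1$.

We can pass from $(26n,25n,n)$ to $(26n+26,25n+25,n+1)$ through admissible triples by adding $(1,1,0)$ twenty-five times, $(1,0,0)$ once and $(0,0,1)$ once. Consider one such step, and mark the data after it by a bar. Then $\omega$ divides $\bar\omega$, $W$ divides $\bar W$, and $\bar h+\bar N=h+N+1$. The polynomial
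\[
\bar P\,\frac{\bar W}W\,Q-P\bar Q=P\,(\bar P\bar WF-\bar Q)-\bar P\,\frac{\bar W}W\,(PWF-Q)
\]
is divisible by $\omega$. Its degree is at most $h+\bar h+\bar N-2=2h+N-1$, so it is zero. Thus $R=Q/(PW)$ is one and the same rational function along the whole infinite chain of triples.

The function $PW(F-R)$ vanishes at the $2h+N$ zeros of $\omega$, and $W$ vanishes at none of them. Therefore $F-R$ has more than $h$ zeros in $|u|\le1$, counted with multiplicity. As $h$ is unbounded and $F-R$ is meromorphic in the plane, $F=R$.
\end{proof}

\section{Proof of the Main Theorem}

\begin{proof}[Proof of Theorem \ref{thmMain}]
If $F$ is a rational function, then $F\in\Q(u)$ because the $F_m$ are rational. So $\xi=F(1)$ is rational.

Conversely, suppose that $\xi\in\Q$ and that $F$ is not a rational function. Form the polynomial $\widetilde\Delta$ of Theorem \ref{thmDen} with the exponents $e_d$ of Section 6. By \eqref{eqDegOmega}, \eqref{eqDegDelta} and Theorem \ref{thmSum},
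\[
\deg_q\widetilde\Delta\le\Big(\frac{26597}3-\frac{214139}{30}+1537\Big)n^3+O(n^2)=3264.7\,n^3+O(n^2).
\]
So for large $n$ the product $q^{-3265n^3}\widetilde\Delta$ is a polynomial in $1/q,A_0,A_1,A_2,c,X$ with integer coefficients. Its total degree in the last five variables is at most $C_0n^2$, for an absolute integer constant $C_0$. Now substitute the numerical values, with $X=\xi$, and let $\delta$ be a common denominator of $A_0,A_1,A_2,c,\xi$. Then
\[
I=\delta^{C_0n^2}\,p^{3265n^3}\,\Omega\,\Delta(\xi)\prod_{d=1}^{K-1}\Phi_d(q)^{e_d}
\]
is an integer.

The number $\Omega$ is a product of $O(n^2)$ bounded factors, none of which is zero by \eqref{eqHyp}. The cyclotomic product is nonzero, and by \eqref{eqPhi} and Theorem \ref{thmSum} its modulus is at most $e^{O(n^2\log n)}$. Since $9802/3>3267$, Theorem \ref{thmSize} gives
\[
|I|\le|p|^{-2n^3+O(n^2\log n)}.
\]
Hence $I=0$, and so $\Delta(\xi)=0$, for all admissible triples of high level. This contradicts Theorem \ref{thmNonzero}.
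\end{proof}

\begin{rem}
The same proof applies when $\Q$ is replaced by an imaginary quadratic field and $p$ by an integer of that field with $|p|>1$. The margin in the last inequality is narrow, and we make no claim about transcendence.
\end{rem}

\section{Applications}

In this section $q=1/p$ with $p\in\Z$ and $|p|\ge2$. We begin with the case $a=q$, which is Fine's function.

\begin{cor}
Let $b,c,z$ be nonzero rational numbers outside $\{1,q^{-1},q^{-2},\dots\}$, with $|z|<1$. If $b/c\notin q^{\Z}$ and $bz/c\notin\{q^{-1},q^{-2},\dots\}$, then
\[
\sum_{k=0}^\infty\frac{(b;q)_k}{(c;q)_k}\,z^k
\]
is irrational.
\end{cor}

\begin{proof}
With $A(u)=z(1-qu)(1-bu)$, equation \eqref{eqFE} reduces to
\[
(1-cu)\big(F(u)-1\big)=z(1-bu)F(qu).
\]
The poles of $F$ lie in $c^{-1}q^{\Z}$. If $F$ were rational, a pole of largest modulus would be $q/b$. So $F$ would be a nonzero polynomial with $F(q/c)=0$. Its degree $m\ge1$ would satisfy $bz/c=q^{-m}$, which is excluded. Now apply Theorem \ref{thmMain}.
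\end{proof}

In the case $c=bq$ we have $F(u)=(1-bu)\sum_kz^k/(1-bq^ku)$, which has infinitely many poles. So Theorem \ref{thmMain} also contains Zudilin's theorem on the generalized $q$-logarithm \cite{Zud}.

The next series is a $q$-analogue of the complete elliptic integral of the first kind.

\begin{cor}
For every rational $z$ with $0<|z|<1$, the number
\[
\sum_{k=0}^\infty\frac{(q;q^2)_k^2}{(q^2;q^2)_k^2}\,z^k
\]
is irrational.
\end{cor}

\begin{proof}
Apply Corollary \ref{corMain} in base $q^2$ with $a=b=q$ and $c=q^2$.
\end{proof}

The $q$-Gauss sum turns Theorem \ref{thmMain} into a statement about infinite products.

\begin{cor}\label{corProd}
Let $x_1,x_2,y_1,y_2$ be nonzero rational numbers outside $\{1,q^{-1},q^{-2},\dots\}$ such that $x_1x_2/(y_1y_2)\in q^{\Z}$. Then
\[
\frac{(x_1,x_2;q)_\infty}{(y_1,y_2;q)_\infty}
\]
is rational if and only if $x_i/y_j\in q^{\Z}$ for some $i$ and $j$.
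\end{cor}

\begin{proof}
If one quotient $x_i/y_j$ lies in $q^{\Z}$, then so does the complementary one, and the product reduces to finitely many factors. Suppose that no quotient lies in $q^{\Z}$. Multiplying one of the four numbers by a positive power of $q$ changes the product by a nonzero rational factor. So we may assume that all four have modulus less than $1$ and that $x_1x_2=y_1y_2$. Either no $x_i$ or no $y_j$ lies in $q^{\Z}$. After passing to the reciprocal if necessary, we may assume the former. Take $a=y_1/x_1$, $b=y_1/x_2$, $c=y_1$ and $z=c/ab=y_2$. By \eqref{eqGauss} the product equals ${}_2\phi_1(a,b;c;q,z)$, and Corollary \ref{corMain} applies.
\end{proof}

\begin{cor}
Let $q=r^{-m}$ with integers $r,m\ge2$. If $\alpha$ and $\beta$ are positive elements of $\frac1m\Z\setminus\Z$, then the $q$-beta function
\[
B_q(\alpha,\beta)=(1-q)\,\frac{(q,q^{\alpha+\beta};q)_\infty}{(q^\alpha,q^\beta;q)_\infty}
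\]
is irrational.
\end{cor}

\begin{proof}
This is Corollary \ref{corProd} with $x_1=q$, $x_2=q^{\alpha+\beta}$, $y_1=q^\alpha$ and $y_2=q^\beta$.
\end{proof}

\end{document}
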